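\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym,tikz}
\usepackage[margin=1in]{geometry}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cu}[1]{{\subset}_{#1}\,}
\newcommand{\ca}[1]{\,{\supset}_{#1}}
\newcommand{\st}[1]{\par\medskip\textbf{#1}}

\title{Crossing arcs of alternating knots need not be canonical edges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}\footnotesize
\textbf{Abstract.} Sakuma and Weeks conjectured in 1995 that every crossing arc of a reduced alternating diagram of a hyperbolic link is isotopic to an edge of the canonical decomposition. We give an infinite family of alternating knots for which this is false. We also construct alternating knots with an edge label of negative imaginary part. These disprove a conjecture of Thistlethwaite and Tsvietkova, and Tsvietkova's conjecture on cross-sectional convexity. The three conjectures fail for all but an exponentially small proportion of prime alternating knot diagrams.
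\end{quote}

\section{Overview}

The complement of a hyperbolic alternating knot contains two distinguished finite sets of arcs. A reduced alternating diagram gives the \emph{crossing arcs}, which join the two strands at each crossing. The hyperbolic metric gives the edges of the \emph{canonical decomposition} of Epstein and Penner (\cite{EP}). Sakuma and Weeks conjectured that every arc of the first kind is isotopic to an arc of the second kind (\S III.1 in \cite{SW}; see also Conjecture 14.34 in \cite{Purcell}).

We show that the conjecture is false. Take the complete graph on four vertices, and replace each edge of a 4-cycle by sufficiently many parallel edges. With a suitable choice of parities, the result is the Tait graph of an alternating knot. One of its crossing arcs is not even homotopic to an edge or a diagonal of a canonical cell (Theorem 3.1). Moreover, there is a tangle whose presence forces such a crossing arc in any prime reduced alternating diagram, whatever the sizes of the cusps (Theorem 5.1). It follows that almost every large prime alternating knot diagram is a counterexample (Theorem 5.2).

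The earlier evidence was in favor of the conjecture. Sakuma and Weeks verified it for several symmetric families. For 2-bridge links it follows from the work of Akiyoshi, Sakuma, Wada and Yamashita (\cite{ASWY}) and of Gu\'eritaud (\cite{Gueritaud}; see also \cite{GF}). Crossing arcs are known to be homotopic to geodesics in general (\cite{TT, SY}). Thistlethwaite and Tsvietkova used this to describe the hyperbolic structure by complex labels on the crossings and edges of the diagram, and conjectured that all edge labels have non-negative imaginary part (Conjecture 3.2 in \cite{TT}). Tsvietkova then found conditions on the labels under which the crossing arcs are edges of a geodesic triangulation (\cite{Ts}). Her argument rests on a property of the two checkerboard polyhedra called cross-sectional convexity, which she conjectured for all hyperbolic alternating links (Conjecture 6.3 in \cite{Ts}).

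We disprove these two conjectures as well, again for almost every diagram (Theorem 4.1, Corollary 4.4, Theorem 5.2). The experiments of \cite{TT} also led to the conjecture that crossing arcs have length at most $\log 8$ (Conjecture 5.12 in \cite{FKP}). With the normalization of \cite{TT}, where meridians have length 1, the arcs of Theorem 3.1 have lengths tending to $\log 9.616\ldots$. We do not settle the weaker conjecture that crossing arcs are isotopic to geodesics.

Our method is to let twist regions become infinitely long, so that the geometry near a crossing can be computed by hand. Near a single crossing surrounded by four such twist regions, the limit depends on one complex number $z$. A second geodesic always meets the crossing geodesic, and the crossing geodesic is not canonical if $|z|^2>8$. Limits of 2-bridge links give exactly $|z|^2=8$. Closing up the same configuration differently gives a larger value. The edge labels are treated similarly: we find a limit in which a label equals $1/2$, and perturb it to both sides of the real axis.

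We rely on Adams' theorems on augmented links and belted sums (\cite{Adams1, Adams2}). Conway sums were used in \cite{FKP2} to make the meridian of a belt long, and we use them in the same way. The passage from one example to a generic statement follows the strategy that Futer, Taylor and Worden used for veering triangulations (\cite{FTW}).

Section 2 fixes notation and collects the results we quote. Section 3 contains the counterexamples to the conjecture of Sakuma and Weeks, and Section 4 deals with edge labels. In Section 5 we show that both phenomena are typical. Section 6 discusses the examples and what remains open.

\section{Meridians, horoballs and tangles}

We record parabolic isometries by vectors, as is customary (see, for example, \cite{Mathews}). For $v,w\in\mathbb C^2$ let $[v,w]$ be their determinant, and for $v\ne0$ define $P_v\in SL_2(\mathbb C)$ by $P_v w=w+[v,w]v$. A parabolic isometry of $\mathbb H^3$ has a unique lift of trace 2. This lift equals $P_v$ for some $v$, unique up to sign, which we call the \emph{vector} of the isometry. The fixed point is the line $\mathbb Cv\in\mathbb{CP}^1$. For $g\in SL_2(\mathbb C)$ we have
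\begin{equation}\label{basic}
gP_vg^{-1}=P_{gv},\qquad P_v^{-1}=P_{iv},\qquad \tr(P_vP_w)=2-[v,w]^2 .
\end{equation}

A point $y=(\xi,t)$ of the upper half-space determines the positive definite Hermitian form
\[
|v|_y^2=\frac{|v^{(1)}-\xi v^{(2)}|^2+t^2|v^{(2)}|^2}{t},\qquad v=(v^{(1)},v^{(2)}),
\]
and $|gv|_{gy}=|v|_y$. If $v=(1,0)$, then $P_v$ is the translation by 1 and $|v|_y^2=1/t$. Hence for every $v$, the set $\{y: |v|_y^2\le h\}$ is the horoball on whose boundary $P_v$ translates by $h$, and the signed distance from $y$ to this horoball is $\log(|v|_y^2/h)$. For $h=1$, the distance between the horoballs of $v$ and $w$ is $\log|[v,w]|^2$. Lengths of cusp-to-cusp geodesics are always measured between these horoballs, with $v,w$ vectors of meridians.

Choose cusp neighborhoods in a hyperbolic link complement, and lift them to horoballs. A cell of the canonical decomposition, lifted to $\mathbb H^3$, is the convex hull of the centers of the horoballs nearest to some point $y$. For a knot the decomposition does not depend on the choice.

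We say that a pair of vectors $(v,v')$ \emph{dominates} a pair $(w,w')$ if the Hermitian matrix
\[
vv^*+v'v'^*-ww^*-w'w'^*
\]
is positive definite. This condition is open. It is invariant under $SL_2(\mathbb C)$ and under changes of sign.

\st{Lemma 2.1.} \emph{Let $v,w$ be vectors of meridians of one component of a hyperbolic link, and let $v',w'$ be vectors of meridians of one component, possibly the same. If $(v,v')$ dominates $(w,w')$, then for every choice of cusp neighborhoods, no canonical cell has both $\mathbb Cv$ and $\mathbb Cv'$ as vertices.}

\st{Proof.} Let $h,h'$ be the meridian lengths on the two cusps. If there is such a cell, then the horoballs of $v$ and $v'$ are both nearest to some point $y$. So for some $\kappa>0$,
\[
|v|_y^2=\kappa h\le|w|_y^2,\qquad |v'|_y^2=\kappa h'\le|w'|_y^2 .
\]
On the other hand, $|v|_y^2=\tr(Hvv^*)$ for a positive definite matrix $H$ depending only on $y$. A product of two positive definite matrices has positive trace, so $|v|_y^2+|v'|_y^2>|w|_y^2+|w'|_y^2$. This is a contradiction. $\Box$

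\medskip
We read tangle diagrams from left to right, and number the strands at each level from top to bottom. The letter $\sigma_j$ is a crossing of the strands $j,j+1$ in which the descending strand is on top, and $\sigma_j^{-1}$ is the opposite crossing. The letter ${\subset}_j$ creates two strands in positions $j,j+1$ that are joined on the left, and ${\supset}_j$ joins these two strands on the right. A \emph{tangle} begins and ends with two strands. We write $Z+Z'$ for concatenation, and $kZ$ for a sum of $k$ copies of $Z$. To form the \emph{closure} of $Z$, place $Z$ along the equator of the projection sphere and join its right ends to its left ends. The \emph{axis} of $Z$ is the circle that meets the projection sphere orthogonally at the two poles.

Our examples are built from three tangles (Fig.~1):
\[
X=\sigma_1,\qquad T=\cu2\sigma_1^a\sigma_3^b\;\sigma_2^{-1}\;\sigma_1^c\sigma_3^d\ca2,\qquad R=\cu1\sigma_2^{-1}\sigma_3\;\sigma_2^{-n}\ca1 .
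\]
The integers $a,b,c,d,n$ are positive unless we say otherwise. The letter $\sigma_2^{-1}$ of $T$ is its \emph{central crossing}. Shade the regions that lie below an even number of strands. All crossings of $X,T,R$ then sit in the same way relative to the shading, so sums of these tangles have alternating closures. The \emph{Tait graph} has a vertex for each shaded region and an edge for each crossing. A diagram is connected, prime and reduced exactly when this graph is 2-connected. Prime diagrams are understood to be connected.

\begin{center}
\begin{tikzpicture}[scale=0.7,thick,over/.style={preaction={draw=white,line width=6pt}}]
\draw (0,3)--(6.4,3); \draw (0,0)--(6.4,0);
\draw (2.5,2)--(0.9,2) arc (90:270:0.5) --(2.5,1);
\draw (3.7,2)--(5.3,2) arc (90:-90:0.5) --(3.7,1);
\draw (2.5,2) to[out=0,in=180] (3.7,1);
\draw[over] (2.5,1) to[out=0,in=180] (3.7,2);
\draw (6.4,0) to[out=0,in=180] (8.6,3);
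\draw[over] (6.4,3) to[out=0,in=180] (8.6,0);
\draw[fill=white] (1.1,1.8) rectangle (2.1,3.2); \node at (1.6,2.5) {$a$};
\draw[fill=white] (1.1,-0.2) rectangle (2.1,1.2); \node at (1.6,0.5) {$b$};
\draw[fill=white] (4.1,1.8) rectangle (5.1,3.2); \node at (4.6,2.5) {$c$};
\draw[fill=white] (4.1,-0.2) rectangle (5.1,1.2); \node at (4.6,0.5) {$d$};
\begin{scope}[xshift=11.5cm]
\draw (1,2) arc (270:90:0.5) --(5.3,3) arc (90:-90:0.5) --(2,2);
\draw (1,2) to[out=0,in=180] (2,1) --(2.6,1);
\draw[over] (0,1)--(1,1) to[out=0,in=180] (2,2);
\draw (0,0)--(2.6,0) to[out=0,in=180] (3.6,1)--(6.2,1);
\draw[over] (2.6,1) to[out=0,in=180] (3.6,0)--(6.2,0);
\draw[fill=white] (4,0.8) rectangle (5.1,2.2); \node at (4.55,1.5) {$-n$};
\node at (2.3,1.3) {$e$};
\end{scope}
\end{tikzpicture}

Fig.~1. The tangles $T+X$ (left) and $R$ (right). Boxes are horizontal twist regions.
\end{center}

A \emph{crossing circle} for a diagram meets the projection sphere orthogonally in two distinct regions, and bounds a \emph{crossing disk} that the link punctures twice. Let $T^\circ$ be $T$ with a crossing circle around each of its four twist regions, placed at the end nearest to the central crossing. Let $R^\circ$ be $R$ with a crossing circle at the left end of $\sigma_2^{-n}$. We use the following known results.

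\medskip
(A) (\cite{Menasco, Adams2}; see also Theorem 2.1 in \cite{Adams3}.) A prime reduced alternating diagram, other than the standard diagram of a $(2,m)$-torus link, represents a hyperbolic link. The link stays hyperbolic when we add crossing circles with disjoint disks, provided that no two circles meet the same pair of regions.

\medskip
(B) (\cite{Adams1}.) A twice-punctured disk in a hyperbolic link complement is isotopic to a totally geodesic thrice-punctured sphere. Disjoint, non-parallel disks give disjoint totally geodesic surfaces. Thus if we cut along disjoint disks, every piece $Y$ that is not a product is hyperbolic with totally geodesic boundary. By Mostow--Prasad rigidity applied to the double, its metric and the holonomy of $\pi_1(Y)$ depend only on $Y$. Every gluing of such pieces is realized by isometries. In particular, adding or removing crossings next to a crossing disk preserves hyperbolicity, and only reglues the manifold along that disk.

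\medskip
(C) (\cite{Thurston}.) Fill some cusps of a hyperbolic link complement $M$, with coefficients tending to infinity. Then the resulting manifolds or orbifolds are eventually hyperbolic, and their holonomy representations converge on $\pi_1(M)$ to that of $M$, after conjugation. Filling a crossing circle along a slope $\pm1/k$ deletes the circle and inserts $k$ full twists of either chosen sign.

\medskip
At each level of a tangle, let $\mu_j$ be the Wirtinger meridian of the $j$th strand. It is based above the diagram and passes under the strand from top to bottom. The letters $\sigma_j$ and $\sigma_j^{-1}$ replace $(\mu_j,\mu_{j+1})$ by
\begin{equation}\label{artin}
(\mu_j\mu_{j+1}\mu_j^{-1},\ \mu_j)\qquad\text{and}\qquad(\mu_{j+1},\ \mu_{j+1}^{-1}\mu_j\mu_{j+1})
\end{equation}
respectively. In both cases the crossing arc has a lift that joins the fixed points of $\mu_j$ and $\mu_{j+1}$. Strands joined by ${\subset}_j$ or ${\supset}_j$ have inverse meridians. Passing through a crossing circle conjugates two adjacent meridians by a parabolic that commutes with their product. It follows that the product
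\[
\Lambda=P_{v_1}P_{v_2}\cdots
\]
over the vectors of all meridians at one level does not depend on the level. It represents the longitude of the axis.

\st{Lemma 2.2.} \emph{In a hyperbolic link complement, let $v,v'$ be the vectors of the meridians $\mu_j,\mu_{j+1}$ of two strands entering a crossing disk. Then $[v,v']=\pm2$. The image of $\mathbb Rv+\mathbb Rv'$ in $\mathbb{CP}^1$ bounds a plane that covers the totally geodesic disk. If $[v,v']=2$, then $P_vP_{v'}=-P_{v+v'}^{-1}$.}

\st{Proof.} The two meridians generate the group of the punctured disk. So they do not commute, and their product is parabolic. By \eqref{basic}, $[v,v']^2=4$. Then $P_v$ and $P_{v'}$ preserve $\mathbb Rv+\mathbb Rv'$, and the corresponding circle is the limit set of the group. If $[v,v']=2$, both sides of the last identity send $v$ to $-3v-2v'$ and $v'$ to $2v+v'$. $\Box$

\section{Crossing arcs that are not canonical edges}

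Let $D(a,b,c,d)$ be the closure of $T+X$. Its shaded regions are the polar regions $N,S$ and the regions $W,E$ to the left and right of the central crossing. The Tait graph is the 1-skeleton of a tetrahedron, in which the edges $NW, SW, NE, SE$ have multiplicities $a,b,c,d$. The edge $WE$ is the central crossing, and the edge $NS$ is $X$. By (A), the link is hyperbolic, and so is the closure $L^\circ$ of $T^\circ+X$.

Let $s_1,\dots,s_4$ be the four strands just to the left of the central crossing. Suppose $b,d$ are even and $c$ is odd, and remove the twist region $\sigma_1^a$. Two arcs remain. One contains $s_1,s_2$ and has both ends on the right of the removed twist region. The other contains $s_3,s_4$ and has both ends on its left. Hence $D(a,b,c,d)$ is a knot diagram for every $a$.

\st{Theorem 3.1.} \emph{Let $b,d$ be even and $c$ be odd. If $a,b,c,d$ are sufficiently large, then the arc at the central crossing of $D(a,b,c,d)$ is not homotopic to an edge of the canonical decomposition of the knot complement, nor to a diagonal of any cell. As $a,b,c,d\to\infty$, the length of the geodesic homotopic to this arc tends to}
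\[
\log\big(4\varphi+4\varphi^{-1/2}\big)=\log 9.616\ldots,\qquad\text{where }\ \varphi=\frac{1+\sqrt5}{2}.
\]

We first compute in the complement of $L^\circ$. Let $v_1,\dots,v_4$ be the vectors of the meridians $\mu_1,\dots,\mu_4$ of $s_1,\dots,s_4$, and put
\[
w=P_{v_3}v_4,\qquad z=[v_3,v_2].
\]
Thus $w$ is the vector of the meridian $\mu_3\mu_4\mu_3^{-1}$.

\st{Lemma 3.2.} \emph{We have $z\neq0$, and the signs of the vectors can be chosen so that}
\begin{equation}\label{vectors}
v_1=\frac2z(v_3-v_2),\qquad w=\frac2z(v_3+v_2),\qquad z-4+\frac8z=\pm iz .
\end{equation}

\st{Proof of Lemma 3.2.} The loops $\mu_j$ miss the four crossing disks. By (B), their holonomy does not depend on $a,b,c,d$, so we may take $a=b=c=d$.

By \eqref{artin}, the vectors just to the right of the central crossing are $v_1,v_3,P_{v_3}^{-1}v_2,v_4$. Applying Lemma 2.2 to the four disks, we see that each of
\[
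[v_1,v_2],\qquad [v_1,v_3],\qquad [v_3,v_4]=[v_3,w],\qquad [P_{v_3}^{-1}v_2,v_4]=[v_2,w]
\]
equals $\pm2$. Choose the signs of $v_2,v_3,v_4$ so that the first three equal 2, and write the fourth as $-2\epsilon$ with $\epsilon=\pm1$. If $z=0$, then $v_2=v_3$. The disks at $\sigma_1^a$ and $\sigma_1^c$ are then covered by the same plane. This is impossible, since they are bounded by different components of the link. So $v_2,v_3$ form a basis, and the four determinants give
\[
v_1=\frac2z(v_3-v_2),\qquad w=\frac2z(\epsilon v_3+v_2).
\]

We now compute $\tr\Lambda$ in two ways. By Lemma 2.2, $\Lambda=P_{v_1+v_2}^{-1}P_{v_3+v_4}^{-1}$. Hence $\tr\Lambda=2-x^2$, where $x=[v_1+v_2,v_3+v_4]$. Since $v_4=w-2v_3$, we have
\[
v_1+v_2=\Big(1-\frac2z\Big)v_2+\frac2z\,v_3,\qquad v_3+v_4=\frac2z\,v_2-\Big(1-\frac{2\epsilon}z\Big)v_3 ,
\]
and therefore
\begin{equation}\label{x}
x=z-4+\frac8z\quad\text{if }\epsilon=1,\qquad\qquad x=z\quad\text{if }\epsilon=-1 .
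\end{equation}

For the second computation, consider the rotation of the tetrahedron that exchanges $N$ with $W$ and $S$ with $E$. It preserves the Tait graph, because $a=b=c=d$. Extend it to a rotation of $S^3$ that preserves each side of the projection sphere. This rotation preserves the alternating link and exchanges $X$ with the central crossing. After sliding the crossing circles along their twist regions, it gives an orientation-preserving symmetry of $L^\circ$.

The matrix $\Lambda$ is the product of the lifts of the two meridians that we meet when we go from $N$ to $S$ just beside $X$, on either side of it. For one of the two sides, the symmetry takes this path to the path from $W$ to $E$ just above the central crossing. The latter path meets the meridians $\mu_2^{-1}$ and $\mu_3$. By Mostow--Prasad rigidity the symmetry acts on the holonomy by a conjugation, so
\[
\tr\Lambda=\tr(P_{v_2}^{-1}P_{v_3})=2-[iv_2,v_3]^2=2+z^2 .
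\]
Thus $x=\pm iz$. As $z\ne0$, this rules out $\epsilon=-1$, and \eqref{vectors} follows. $\Box$

\st{Lemma 3.3.} \emph{We have $|\re z|\le|\im z|$.}

\st{Proof of Lemma 3.3.} By Lemma 2.2, the disks at $\sigma_1^a$ and $\sigma_3^b$ are covered by planes whose boundary circles come from $\mathbb Rv_1+\mathbb Rv_2$ and $\mathbb Rv_3+\mathbb Rv_4=\mathbb Rv_3+\mathbb Rw$. These planes are disjoint by (B), so the circles have at most one common point. For real $s$ and $t$, the vectors
\[
v_1+2sv_2=\frac2z\big((sz-1)v_2+v_3\big),\qquad w-2tv_3=\frac2z\big(v_2+(1-tz)v_3\big)
\]
give points on the first and the second circle. The points coincide when $(sz-1)(1-tz)=1$, that is, when $stz^2-(s+t)z+2=0$. This holds if
\[
st=\frac2{|z|^2},\qquad s+t=\frac{4\re z}{|z|^2}.
\]
The last two equations have a real solution with $s\ne t$ whenever $2(\re z)^2>|z|^2$. In that case $(s,t)$ and $(t,s)$ give two distinct common points of the circles. Hence $2(\re z)^2\le|z|^2$. $\Box$

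\st{Proof of Theorem 3.1.} By \eqref{vectors}, either $z$ or $\bar z$ is a root of $(1-i)\zeta^2-4\zeta+8$. Put $\beta=\varphi^{-1/2}+i\varphi^{1/2}$, so that $\beta^2=-1+2i$. The two roots are
\[
(1+i)(1+\beta)\approx0.514+3.058\,i,\qquad (1+i)(1-\beta)\approx1.486-1.058\,i .
\]
Lemma 3.3 excludes the second. Therefore
\[
|z|^2=2|1+\beta|^2=4\varphi+4\varphi^{-1/2}>9 .
\]
The first two formulas in \eqref{vectors} give
\begin{equation}\label{par}
v_1v_1^*+ww^*=\frac8{|z|^2}\,(v_2v_2^*+v_3v_3^*).
\end{equation}
Since $v_2,v_3$ are independent and $|z|^2>8$, the pair $(v_2,v_3)$ dominates $(v_1,w)$.

For each parity of $a$, the knots in the theorem are obtained from one link $L^\circ$ by filling its four crossing circles. By (C), the vectors of the meridians of the knot converge, up to sign, to the vectors above. Domination is an open condition, so it holds in the knot complement when $a,b,c,d$ are large. The crossing arc has a lift from $\mathbb Cv_2$ to $\mathbb Cv_3$, and by Lemma 2.1 these points are not vertices of a common cell. Finally, the length $\log|[v_2,v_3]|^2$ converges to $\log|z|^2$. $\Box$

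\section{Edge labels with negative imaginary part}

We recall the edge labels of \cite{TT}. Let $e$ be an edge of a reduced alternating diagram of a hyperbolic link, and choose a region adjacent to $e$. Let $p$ be the vector of the meridian of $e$. Let $q,r$ be the vectors for the edges that precede and follow $e$ on the boundary of the region. Normalize so that $p=(1,0)$. The crossing geodesics at the two ends of $e$ then lift to the vertical lines over the fixed points of $P_q$ and $P_r$. The translation between these lines is
\begin{equation}\label{label}
u=\frac{[q,r]}{[p,q]\,[p,r]} .
\end{equation}
The label of $e$ in the chosen region is this translation. The conventions of \cite{TT} may change $u$ by a sign and by complex conjugation, in a way that depends only on the oriented diagram near $e$. The labels on the two sides of $e$ differ by 1.

\st{Theorem 4.1.} \emph{There is a reduced alternating diagram of a hyperbolic knot with an edge whose labels have negative imaginary part.}

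\medskip
We will place the edge $e$ of Fig.~1 in two diagrams so that $\im u$ takes opposite signs. The orientation conventions then play no role.

Call a tangle $Z$, possibly with crossing circles, \emph{hyperbolic} if the complement $M_Z$ of its closure and its axis is hyperbolic. Let $Y_Z$ be $M_Z$ cut along the disk that the axis bounds at the ends of $Z$. Let $l$ be the longitude of the axis given by this disk, and let $m$ be the meridian of the axis that lies in the projection sphere around the north pole. Normalize the cusp so that $l$ is the translation by 1, and let $\omega(Z)$ be the translation corresponding to $m$. We orient $l$ and $m$ in the same way for all $Z$, so that $\im\omega(Z)>0$.

The first two parts of the next lemma are familiar properties of belted sums. The third says that $T^\circ$ shears the cusp of the axis in the direction opposite to $X$, although the two tangles fit in one alternating diagram.

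\st{Lemma 4.2.} \emph{There is a sign $\eta=\pm1$ such that the following hold for all hyperbolic tangles $Z,Z'$.}

(a) \emph{$Z+Z'$ is hyperbolic, and $\omega(Z+Z')=\omega(Z)+\omega(Z')$.}

(b) \emph{$Z+X$ is hyperbolic, and $\omega(Z+X)=\omega(Z)+\eta/2$.}

(c) \emph{$R^\circ$ and $T^\circ$ are hyperbolic, and $\re\omega(T^\circ)=-\eta/4$.}

\st{Proof of Lemma 4.2.} The cusp of the axis meets $Y_Z$ in a Euclidean annulus, which we scale to have circumference 1. Each boundary component of $Y_Z$ contains a unique simple geodesic from the axis to the upper strand, and this geodesic marks a point on the boundary of the annulus. The curve $m$ becomes an arc between the two marked points, with translation $\omega(Z)$. By (B), $M_{Z+Z'}$ is obtained by gluing $Y_Z$ and $Y_{Z'}$ isometrically. The gluing matches the marked points, which proves (a).

Adding $X$ changes the gluing by the isometry that exchanges the two strands. This isometry rotates the boundary of the annulus, so $\omega$ changes by a real constant that does not depend on $Z$. Adding $2X$ is a full twist, which replaces $m$ by $m\pm l$. Hence the constant is $\pm1/2$, which proves (b).

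The tangles $R^\circ+X$ and $T^\circ+X$ are hyperbolic by (A). (The Tait graph of the closure of $R+X$ consists of three paths of lengths $1,2,n$ with common ends.) By (B), $R^\circ$ is hyperbolic, and so is $T^\circ$ for all integers $a,b,c,d$ of either sign. The four crossing disks of $T^\circ$ miss the cusp of the axis, so $\omega(T^\circ)$ does not depend on these integers.

Let $\Delta=\sigma_2\sigma_1\sigma_3\sigma_2\sigma_1\sigma_3$ be the half twist on four strands. In $T^\circ+X$, slide the half twist $X$ to the left. When it passes ${\supset}_2$ it becomes $\Delta$. When it passes $\sigma_1^c\sigma_3^d$ it exchanges these two twist regions, together with their crossing circles. Since $\sigma_2^{-1}\Delta=\sigma_1\sigma_3\sigma_2\sigma_1\sigma_3$, the tangle $T^\circ+X$ is isotopic, with its ends fixed, to
\[
\cu2\sigma_1^{a+1}\sigma_3^{b+1}\;\sigma_2\;\sigma_1^{d+1}\sigma_3^{c+1}\ca2
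\]
with four crossing circles. This is the reflection in the projection sphere of a tangle $T^\circ$ with negative exponents. The reflection reverses the orientation of $S^3$, preserves $m$ and reverses $l$. Therefore $\omega(T^\circ)+\eta/2=-\overline{\omega(T^\circ)}$, which proves (c). $\Box$

\medskip
Let $e$ be the edge of $R$ between its first two crossings, and let $p$ be the vector of its meridian. Let $q,r$ be the vectors for the upper and the lower left end of $R$. Then \eqref{label} is the translation associated with $e$ and the region between these two ends.

\st{Lemma 4.3.} \emph{Let $Z$ be a hyperbolic tangle that begins with $R^\circ$. For large $k$, the closure of $kZ$ is hyperbolic, and the edge $e$ of its first summand has}
\[
u=\frac12-\frac{\pi^2}{32\,k^2\,\omega(Z)^2}+o(k^{-2}).
\]
\emph{In particular, if $\re\omega(Z)\neq0$, then $\im u$ has the sign of $\re\omega(Z)$ for large $k$.}

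\st{Proof of Lemma 4.3.} We begin in $M_Z$. By \eqref{artin}, the strands entering the crossing circle of $R^\circ$ have vectors $q$ and $P_pr$. By Lemma 2.2 we may choose signs so that $[q,P_pr]=-2$. Put $x=[q,r]$. Since $[q,P_pr]=x-[p,q][p,r]$, we obtain
\begin{equation}\label{thread}
[p,q]\,[p,r]=x+2 .
\end{equation}
Lemma 2.2, applied to the disk of the axis, gives $x=\pm2$. If $x=-2$, then $P_p$ fixes $q$ or $r$, and the pair $(q,P_pr)$ equals $(P_pq,P_pr)$ or $(q,r)$. Then the disks of the axis and of the crossing circle give the same totally geodesic surface, which is impossible. So $x=2$.

Now fill the axis so that $m$ becomes a rotation by $2\pi/k$, keeping the other cusps complete. For large $k$ this gives a hyperbolic orbifold, by (C). Its $k$-fold cyclic cover branched over the axis is the complement of the closure of $kZ$. The three meridians lie in a ball that misses the axis, so we may compute $u$ in the orbifold. The longitude of the crossing circle is still parabolic. By continuity we still have $[q,P_pr]=-2$, so \eqref{thread} holds and $u=x/(x+2)$, where now $x\to2$ as $k\to\infty$.

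Let $\lambda$ be the complex length of $l$, taken near 0. The ratio of the complex lengths of $l$ and $m$ tends to the ratio of their translations in $M_Z$ (\S4 in \cite{NZ}). Hence
\[
\lambda=\pm\frac{2\pi i}{k\,\omega(Z)}\,(1+o(1)).
\]
The matrix $P_qP_r$ represents $l^{\pm1}$, so $2-x^2=-2\cosh(\lambda/2)$ and $x=2\cosh(\lambda/4)$. It follows that
\[
u=\frac{x}{x+2}=\frac12+\frac12\tanh^2\frac\lambda8=\frac12+\frac{\lambda^2}{128}+O(\lambda^4),
\]
which is the stated expansion. For the last claim, note that $\im(-\omega^{-2})=2\re\omega\,\im\omega/|\omega|^4$. $\Box$

\st{Proof of Theorem 4.1.} Take $a,b,d,n$ even and $c$ odd. Then $T$ and $R$ have no closed components. The tangle $T$ joins its upper left end to its upper right end, while $R$ joins its upper left end to its lower right end. Put
\[
Z_1=R^\circ+2jX,\qquad Z_2=R^\circ+jT^\circ .
\]
By Lemma 4.2, these tangles are hyperbolic, and for large $j$ the numbers $\re\omega(Z_1)$ and $\re\omega(Z_2)$ have opposite signs. Fix such a $j$ and a large odd $k$. By Lemma 4.3, $\im u$ is non-zero and has opposite signs in the closures of $kZ_1$ and $kZ_2$.

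Each of the two closures is a prime reduced alternating knot diagram together with crossing circles. Fill these circles so as to lengthen the twist regions. By (C), sufficiently long fillings give two hyperbolic alternating knots in which $\im u$ still has opposite signs. Orient them so that $e$ has the same direction in both. The two diagrams agree near $e$, so in one of them the labels of $e$ have negative imaginary part. $\Box$

\medskip
The checkerboard polyhedra are called \emph{cross-sectionally convex} in \cite{Ts} if, once their edges are made geodesic, the cross-sections at their ideal vertices have all interior angles in $(0,\pi)$. If an edge of the diagram has labels $u_0$ and $u_0+1$, then one of these angles is $\arg\big(u_0/(u_0+1)\big)$ (see the proof of Lemma 3.1 in \cite{Ts}). This angle lies in $(0,\pi)$ only if $\im u_0>0$.

\st{Corollary 4.4.} \emph{There is a hyperbolic alternating knot whose checkerboard polyhedra are not cross-sectionally convex.}

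\section{Typical alternating diagrams}

A diagram \emph{contains} a tangle $Q$ if some disk in the projection sphere meets the diagram in a copy of $Q$.

\st{Theorem 5.1.} \emph{There are alternating tangles $Q_1,Q_2$ without closed components that have the following properties. Let $D$ be any prime reduced alternating link diagram.}

(a) \emph{If $D$ contains $Q_1$, then the link is hyperbolic, and $D$ has a crossing arc that is not homotopic to a canonical edge for any choice of cusp neighborhoods. The corresponding geodesic has length greater than $\log9$.}

(b) \emph{If $D$ contains $Q_2$, then the link is hyperbolic, and $D$ has an edge label with negative imaginary part.}

\medskip
We need a version of (C) that is uniform over all manifolds. It is due to Hodgson and Kerckhoff and to Brock and Bromberg (\cite{HK, BB}; see Theorem 1.2 and \S1.3 in \cite{FPS} for explicit constants). The \emph{normalized length} of a slope is its length on a cusp torus divided by the square root of the area of the torus.

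\medskip
(D) For all $\varepsilon>0$ and $J>1$ there is $L_0$ with the following property. Let $M$ be a hyperbolic 3-manifold of finite volume, and fill one cusp along a slope of normalized length at least $L_0$. Then the filled manifold is hyperbolic, and the inclusion of the $\varepsilon$-thick part of $M$ into it is isotopic to a $J$-bilipschitz embedding.

\st{Proof of Theorem 5.1.} In the proofs of Theorems 3.1 and 4.1, fill all crossing circles but one. For (a), keep the circle at $\sigma_1^a$. For (b), use the diagram that gives the negative label, and keep any one circle. Cut the resulting knot diagram open along the disk of the remaining circle. This gives a hyperbolic alternating tangle $U$ without closed components, whose axis is that circle.

If the fillings are long enough, then by (C) the holonomy of $M_U$ satisfies the following condition $(*)$. For (a), the condition is that $(v_2,v_3)$ dominates $(v_1,w)$ and $|[v_2,v_3]|^2>9$. For (b), it is that the labels of $e$ have negative imaginary part. In both cases $(*)$ is an open, conjugation-invariant condition on finitely many meridians in $\pi_1(Y_U)$.

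Let $V$ be a vertical twist of three crossings, with the sign for which $U+V$ is alternating. Adding two horizontal crossings to $V$ gives a tangle whose closure is the standard diagram of the knot $5_2$. So $V$ is hyperbolic by (A) and (B). We claim that for large $k$, the condition $(*)$ holds for the link of every prime reduced alternating diagram $D$ that contains $U+kV$.

Write $D$ as the closure of $Z=U+kV+Z'$. The two polar regions are distinct, since otherwise a closed curve passing between $U$ and $kV$ would contradict primeness. By (A), both the link and $M_Z$ are hyperbolic. Cut $M_Z$ along the disks that the axis bounds between consecutive summands. By (B), $M_Z$ contains an isometric copy of $Y_U$ and $k$ isometric copies of $Y_V$, with disjoint interiors. Comparing areas on the cusp of the axis gives $\im\omega(Z)\ge k\im\omega(V)$. The link complement is obtained from $M_Z$ by filling along $m$, and the normalized length of $m$ is
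\[
\frac{|\omega(Z)|}{\sqrt{\im\omega(Z)}}\ \ge\ \sqrt{\im\omega(Z)}\ \ge\ \sqrt{k\im\omega(V)} .
\]
This bound does not depend on $Z'$.

Fix a compact connected submanifold $Y_0$ of the interior of $Y_U$ that carries $\pi_1(Y_U)$. For some $\varepsilon>0$, every point of $Y_0$ is the center of an embedded $\varepsilon$-ball in $Y_U$. Hence $Y_0$ lies in the $\varepsilon$-thick part of every $M_Z$.

Suppose the claim fails for a sequence of diagrams with $k\to\infty$. By (D), $Y_0$ embeds in their link complements with bilipschitz constants tending to 1. Lift the embeddings to the universal covers, and compose with isometries so that a base point has a fixed image. By the Arzel\`a--Ascoli theorem, a subsequence converges to a local isometry, which is a developing map for $Y_0$. By equivariance, the holonomy representations converge on $\pi_1(Y_U)$ to that of $Y_U$. So $(*)$ holds far along the subsequence. This contradiction proves the claim.

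Let $Q_1$ and $Q_2$ be the tangles $U+kV$ obtained in the two cases, with $k$ large. They have no closed components, because $V$ joins diagonally opposite ends. Part (b) is now proved. For (a), recall from Section 3 that $s_1,s_2$ lie on one arc of $U$ and $s_3,s_4$ lie on the other. Thus $v_2,v_1$ belong to one component of the link, and so do $v_3,w$. Lemma 2.1 completes the proof. $\Box$

\medskip
In the next statement, diagrams are counted up to orientation-preserving homeomorphism of the sphere. The proof is a standard pattern argument, of the kind used for planar maps in \cite{BGR} and for knot diagrams in \cite{Chapman}.

\st{Theorem 5.2.} \emph{Among the prime reduced alternating knot diagrams with $n$ crossings, the proportion that do not contain both $Q_1$ and $Q_2$ tends to zero exponentially in $n$. Hence all but an exponentially small proportion have a crossing arc that is not a canonical edge, have an edge label with negative imaginary part, and are not cross-sectionally convex.}

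\st{Proof.} Let $a_n$ be the number of diagrams. It is positive for $n\ge3$, and grows at most exponentially (\cite{Tutte}).

Consider a connected alternating tangle without closed components. By twisting two adjacent ends once if necessary, we can make its arcs join diagonally opposite ends, keeping it alternating. We can then substitute it for any crossing of an alternating knot diagram. After a quarter turn of the tangle if necessary, the result is again an alternating knot diagram. For the tangles used below, the substitution is a 2-sum of 2-connected Tait graphs, so the new diagram is prime and reduced.

Take diagrams with $n$ and $n'$ crossings. Delete a neighborhood of a crossing from the second one. The remaining tangle does not join opposite ends, since the diagram has one component. Add one crossing as above, and substitute the tangle for a crossing of the first diagram. The result has $n+n'-1$ crossings. It determines the two original diagrams, up to boundedly many choices, once we know the four edges that meet the boundary of the tangle. So
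\[
a_na_{n'}\le C\,(n+n')^4\,a_{n+n'-1}
\]
for a constant $C$. Thus $\log a_{n+1}$ is superadditive up to a logarithmic error. By the theorem of de Bruijn and Erd\H os (\cite{dBE}), the limit $\gamma=\lim a_n^{1/n}$ exists.

Let $Q$ be $Q_1$ or $Q_2$, with a crossing added if necessary so that it joins opposite ends. Let $Q$ have $\nu$ crossings, and let $b_n$ count the diagrams with $n$ crossings that do not contain $Q$. Fix a small $\delta>0$ and put $j=\lfloor\delta n\rfloor$. In each diagram counted by $b_n$, mark $j$ crossings. A diagram has at most $4n$ symmetries, so there are at least $b_n\binom nj/4n$ marked diagrams. Substitute $Q$ for every marked crossing.

Every copy of $Q$ in the new diagram contains one of the $\nu j$ new crossings, since otherwise it would occur in the old diagram. As $Q$ is connected, a given crossing lies in at most $4\nu$ copies. So the new diagram contains at most $4\nu^2j$ copies of $Q$. The marked diagram is recovered by specifying which of them were inserted. Therefore
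\[
b_n\binom nj\le 4n\cdot2^{4\nu^2j}\,a_{n+(\nu-1)j}.
\]
Since $\binom nj\ge\delta^{-j}$, this gives
\[
\limsup_{n\to\infty} b_n^{1/n}\le\gamma\,\big(\delta\,2^{4\nu^2}\gamma^{\nu-1}\big)^{\delta}.
\]
The right side is less than $\gamma$ when $\delta$ is small. Hence $b_n/a_n$ tends to zero exponentially. The last assertion follows from Theorem 5.1 and the discussion before Corollary 4.4. $\Box$

\section{Examples and conclusions}

\st{Example 6.1.} Close the braid $\sigma_1^a\sigma_3^b\sigma_2^{-1}\sigma_1^c\sigma_3^d$ by joining strand 2 to strand 3 and strand 1 to strand 4 at each end. This is the 2-bridge link with Conway notation $(a+b,\,1,\,c+d)$. In the limit of long twists, the computation leading to \eqref{x} applies, but now $\Lambda$ is the identity. So $x=0$, which gives $z=2\pm2i$ and $|z|^2=8$. The factor in \eqref{par} is then exactly 1, and the crossing geodesic has length $\log 8$. Thus the 2-bridge links, for which the conjecture of Sakuma and Weeks is a theorem, come arbitrarily close to violating it.

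\st{Example 6.2.} The knots $D(2k,2k,2k+1,2k)$ have $8k+3$ crossings and six twist regions. By Theorem 3.1 they are counterexamples for all large $k$. Our proof gives no explicit bound on $k$. A rough numerical solution of the hyperbolicity equations for $a=b=c=d$ suggests that about six crossings in each long twist region are enough. We have not verified this estimate rigorously, and nothing above depends on it.

\medskip
The conjecture that every crossing arc of a reduced alternating diagram is isotopic to a geodesic remains open. By Theorem 5.2, neither the canonical decomposition nor cross-sectional convexity can establish it for more than an exponentially small proportion of diagrams. We also do not know whether the lengths of crossing geodesics have a universal upper bound. With meridians of length 1, Theorem 3.1 shows that such a bound must be at least $\log(4\varphi+4\varphi^{-1/2})$.

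\end{document}
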